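\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{clm*}{Claim}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\SL}{SL}
\newcommand{\FC}{\mathfrak C}
\newcommand{\hh}{\mathfrak h}
\newcommand{\nn}{\mathfrak n}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\one}{\mathbf 1}

\title[Newelski's conjecture for arbitrary NIP groups]{Haar decompression and Newelski's conjecture\\ for arbitrary NIP groups}
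\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03C45, Secondary 37B05, 60B15}
\keywords{NIP groups, Ellis group, definable amenability, Keisler measures}

\begin{document}

\begin{abstract}
Newelski conjectured that the Ellis group $K$ of a group $G$ definable in an NIP theory is $G/G^{00}$. This is true for definably amenable $G$ and false in general. We prove that it always becomes true after passing to a subgroup: there is a definably amenable type-definable subgroup $H\leqslant G$ with
$$K\cong H/H^{00}$$
as topological groups. The isomorphism lifts Newelski's map, so $H$ meets every coset of $G^{000}$. No assumption is made on the size of the language or of the model.

The subgroup $H$ stabilizes a typical trajectory of the random walk whose steps are distributed according to the Haar decompression of $K$. In particular, the Haar decompression is always the restriction of a generically stable $H$-invariant measure.
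\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Newelski's conjecture beyond amenability}
Let $G$ be a group definable over a model $M$ of an NIP theory. The global types on $G$ which are finitely satisfiable in $M$ form a compact semigroup $S$, the enveloping semigroup of the $G(M)$-flow $S_G(M)$. Let $K$ be its Ellis group. Newelski \cite{New} conjectured that the natural epimorphism $K\to G/G^{00}$ is an isomorphism. Chernikov and Simon \cite{CS} proved this for definably amenable $G$, after the o-minimal case was settled in \cite{CPS}. Without amenability it fails: $\SL_2(\mathbb R)$ has $G=G^{00}$ and $K\cong\mathbb Z/2\mathbb Z$ \cite{GPP}.

In this example $K$ is isomorphic to $B/B^{00}$, where $B$ is a Borel subgroup. So the Ellis group is still a model-theoretic quotient, but of an amenable subgroup. Similar descriptions are known for o-minimal and $p$-adic groups, where algebraic structure theory supplies the subgroup. A general NIP group has no such structure theory. We show that the subgroup exists nevertheless, and that the dynamics produces it.

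Our starting point is the paper of Hoffmann and Krupi\'nski \cite{HK1}. They transfer the Haar measure of $K$ to a measure $\mu_K$ on the enveloping semigroup, its \emph{Haar decompression}. They prove that $\mu_K$ is invariant exactly when the minimal ideal containing $K$ is amenable. We use $\mu_K$, invariant or not, as the step distribution of a random walk.

\subsection*{Main results}
Let $\nn:K\to G/G^{000}_M$ be the refinement of Newelski's map from \cite{KP}.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $G$ be a group definable over a model $M$ of an NIP theory, and let $K$ be its Ellis group over $M$, with the $\tau$-topology. There are a type-definable subgroup $H\leqslant G$ and a homomorphism $\theta:H\to K$ such that:
\begin{enumerate}[(1)]
\item $H$ is definably amenable;
\item $\theta$ induces an isomorphism of topological groups $H/H^{00}\cong K$;
\item $\mu_K$ is the restriction, to a small $|M|^+$-saturated model, of a generically stable $H$-invariant measure on $G$;
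\item $\nn(\theta(h))=hG^{000}_M$ for every $h\in H$.
\end{enumerate}
\end{theorem*}

The subgroup is type-definable over a small set, which in general is larger than $M$. The theorem has consequences whose statements involve no dynamics.

\begin{cor*}[Corollary~\ref{cor:cosets}]
Every NIP group $G$ has a definably amenable type-definable subgroup $H$ with $G=H\cdot G^{000}_M$.
\end{cor*}

The NIP assumption cannot be omitted from the theorem; see Appendix~\ref{sec:A}.

\subsection*{The method}
Observe the walk at two disjoint finite sets of times, and record only the relative positions within each set. We show that no formula can tell whether the two records come from one trajectory or from two coupled ones (Proposition~\ref{prop:interleaving}). We apply this to the formula saying that some group element moves the first record close to the second. It follows that any two coupled trajectories can be aligned by an element of $G$.

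We define $H$ as the stabilizer of one long trajectory. Aligning the trajectory with itself shows that $H$ maps onto $K$. Aligning it with a copy from which several pieces have been cut out gives a gluing property. With gluing, either non-amenability of $H$ or an additional compact quotient of $H$ would contradict the Sauer--Shelah bound.

\subsection*{Earlier work}
The closest results compute $K$ in particular settings. Jagiella \cite{Jag} treats NIP groups with suitable decompositions into definably amenable subgroups. Yao and Zhang \cite{YZ} treat o-minimal and $p$-adic groups through their definably amenable components; see also \cite{PYZ}. There the subgroup is definable, which our theorem does not assert.

For arbitrary NIP groups, $K$ is Hausdorff by \cite{CGK} and \cite{BZ}, and we rely on this. Stonestrom \cite{Sto} bounds the size of $K$ and, under additional hypotheses, its dimension. The abstract form of Newelski's conjecture proved in \cite{HK2} assumes hereditary amenability.

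The measure $\mu_K$ and its idempotence appear, for countable NIP groups, in \cite[Section~4]{CGK}. Chernikov \cite{Che} recently proved that an idempotent \emph{generically stable} measure on an NIP group is the invariant measure of a type-definable subgroup. This does not apply to $\mu_K$, which fails to be generically stable already for $(\mathbb R,+,<)$. Our averaging over many copies of a tuple is in the spirit of the self-averaging arguments in \cite{CGK} and of the sliding arguments in \cite{Sim13}. The symmetrization estimates are classical.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the facts we use. Section~\ref{sec:paths} studies the random walk and proves the alignment and gluing properties. Section~\ref{sec:H} constructs $H$ and $\theta$. Section~\ref{sec:main} proves amenability and identifies the kernel of $\theta$. Appendix~\ref{sec:A} contains the example without NIP.

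\section{Preliminaries}\label{sec:prelim}
Throughout, $T$ is a complete NIP theory, $M\models T$, and $G$ is a definable group. After naming parameters from $M$, it is $\emptyset$-definable. We write $\FC$ for the monster model and $G$ for $G(\FC)$. A convenient monster model will be chosen in Section~\ref{sec:H}. Our general reference is \cite{Sim15}.

\subsection{Groups, measures and NIP}
A type-definable group $H$ has a smallest type-definable subgroup of bounded index, $H^{00}$, which is normal. If $H$ is defined over a model $N$, then elements of $H$ with the same type over $N$ lie in the same coset of $H^{00}$. The quotient $H/H^{00}$ carries the logic topology. We call $H$ \emph{definably amenable} if some global Keisler measure concentrated on $H$ is invariant under left translation by $H$.

We identify Keisler measures with regular Borel probability measures on type spaces.

\begin{fact}[{\cite[Chapter~7]{Sim15}, \cite{CoG}, \cite[Section~6]{CG}}]\label{fact:morley}
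Global measures finitely satisfiable in $M$ are Borel-definable. They are closed under the Morley product
$$(\mu\otimes\nu)(\varphi(x,y))=\int\mu(\varphi(x,b))\,d\nu(b),$$
which is associative and commutes with definable pushforwards in each factor. On a definable group, the convolution $(\mu*\nu)(\varphi(x)):=(\mu\otimes\nu)(\varphi(xy))$ makes these measures a compact semigroup, in which $\mu\mapsto\mu*\nu$ is continuous.
\end{fact}

We write $\mu^{(n)}$ for the $n$-th Morley power. Under a Morley product, the type of any one variable is stochastically independent of the joint type of the others.

\begin{fact}\label{fact:vc}
For every formula $\varphi(x,y)$ there is $d$ such that the instances $\varphi(x,c)$ shatter no set of size $d+1$, and cut out at most $(R+1)^d$ subsets of any set of size $R$. For every Keisler measure, the instances form a totally bounded family with respect to the measure of the symmetric difference.

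Moreover, by \cite[Lemma~5.2]{Mas}, every finite $A\subseteq[-1,1]^R$ satisfies
\begin{equation}\label{eq:massart}
\Av_{\xi\in\{\pm1\}^R}\ \max_{a\in A}\ \sum_{l\leqslant R}\xi_la_l\leqslant\sqrt{2R\log|A|}.
\end{equation}
\end{fact}

\subsection{The Ellis group and its Haar decompression}
Let $S$ be the space of global types on $G$ finitely satisfiable in $M$. Its product is $pq=\tp(ab/\FC)$, where $b\models q$ and $a\models p|_{\FC b}$. The map $p\mapsto pq$ is continuous, and $S$ is the enveloping semigroup of the tame flow $(S_G(M),G(M))$.

Fix a minimal left ideal $\mathcal M$ of $S$ and an idempotent $u\in\mathcal M$. Put $K:=u\mathcal M$, with the $\tau$-topology. We write $\overline K$ for the closure of $K$ in $S$.

\begin{fact}\label{fact:haar}
\begin{enumerate}[(1)]
\item $K$ is a compact Hausdorff topological group \textup{(\cite{CGK}, \cite{BZ}; see \cite[Lemma~3.3]{HK1})}. Let $\hh$ be its normalized Haar measure.
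\item For $F\in C(S)$, the restriction $F|_K$ is $\hh$-measurable. There is a regular Borel probability measure $\mu=\mu_K$ on $S$, concentrated on $\overline K$, with
$$\int_SF\,d\mu=\int_KF\,d\hh\qquad(F\in C(S))$$
\textup{\cite[Corollary~3.5, Lemma~3.7, Remark~3.10]{HK1}}.
\item The retraction $\zeta:\overline K\to K$, $\zeta(p):=up$, is continuous \textup{\cite[Lemma~3.1]{KPR}}.
\end{enumerate}
\end{fact}

We regard $\mu$ as a global Keisler measure finitely satisfiable in $M$. Fix a small $|M|^+$-saturated $N_0\succ M$. Restriction identifies $S$ with a closed subset of $S_G(N_0)$. If $\tp(a/N_0)\in\overline K$, we put $\zeta(a):=\zeta(\tp(a/N_0))$ and call it the \emph{phase} of $a$.

Finally, let $\nn(p):=aG^{000}_M$ for $p\in S$ and $a\models p|_M$. This is a semigroup epimorphism $S\to G/G^{000}_M$. Hence $\nn(u)=1$, $\nn\circ\zeta=\nn$ on $\overline K$, and $\nn|_K$ is onto.

\subsection{Labelled measures}
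A \emph{labelled measure} is a regular measure on $S_G(\FC)\times K$. The group $G\times K$ acts on these by left translation. For a formula $\varphi(x,y)$ and $f\in C(K,[-1,1])$, put
$$\|\sigma\|_{\varphi,f}:=\sup_{g\in G,\ \ell\in K,\ c}\Big|\int\one[\varphi(gx,c)]\,f(\ell\kappa)\,d\sigma(x,\kappa)\Big|.$$
By a \emph{seminorm} we mean a maximum of finitely many such expressions. Seminorms are $(G\times K)$-invariant and separate labelled measures.

A \emph{sample} is a nonempty finite sequence in $G\times K$. We identify it with its normalized counting measure.

\begin{lemma}\label{lem:discrepancy}
For every seminorm and $\varepsilon>0$ there is $n_0$ with the following properties.
\begin{enumerate}[(1)]
\item Given $n\geqslant n_0$ pairs of points of $G\times K$, split each pair at random between two samples. With probability at least $1-\varepsilon$, the two samples are within $\varepsilon$ of each other.
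\item Every sample is within $\varepsilon$ of a sample of length $n_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The translates of $f$ form a compact subset of $C(K)$, so we may replace them by a finite net. The formula $\varphi(gx,c)$ cuts out polynomially many subsets of the $2n$ points. Now (1) follows from \eqref{eq:massart} and Markov's inequality. The usual symmetrization, applied to independent draws from the given sample, deduces (2) from (1).
\end{proof}

\section{Random paths driven by the Haar decompression}\label{sec:paths}

\subsection{Paths and couplings}
We first check that $\mu$ and its powers carry no information beyond the phases.

\begin{lemma}\label{lem:mu}
Let $(y_1,\ldots,y_n)$ be distributed according to $\mu^{(n)}$.
\begin{enumerate}[(1)]
\item The phases $\zeta(y_1),\ldots,\zeta(y_n)$ are independent and Haar distributed.
\item We have $\mu*\mu=\mu$, and $\zeta(y_1y_2)=\zeta(y_1)\zeta(y_2)$ almost surely.
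\item Every formula $\psi(y_1,\ldots,y_n)$ with parameters in $\FC$ coincides almost surely with a measurable condition on the phases.
\end{enumerate}
\end{lemma}

\begin{proof}
Continuous functions on $\overline K$ extend to $S$, so the formula in Fact~\ref{fact:haar}(2) holds for them. Applied to $f\circ\zeta$, it gives $\zeta_*\mu=\hh$. This proves (1).

For (2), let $F\in C(S)$, $f,f'\in C(K)$ and $q\in\overline K$. The map $p\mapsto F(pq)f(\zeta(p))$ is continuous on $\overline K$, and $kq=k\zeta(q)$ for $k\in K$. Hence
$$\int F(pq)f(\zeta(p))\,d\mu(p)=\int_KF(k\zeta(q))f(k)\,d\hh(k).$$
Multiply by $f'(\zeta(q))$ and integrate over $q$:
$$\EE\big[F(y_1y_2)f(\zeta(y_1))f'(\zeta(y_2))\big]=\iint F(k\ell)f(k)f'(\ell)\,d\hh(k)\,d\hh(\ell).$$
Taking $f=f'=1$ gives $\mu*\mu=\mu$. Taking for $F$ a continuous function of the phase gives the second assertion.

For (3), first let $n=1$ and let $C\subseteq S$ be clopen. For $f\in C(K)$ we have $\int\one_C\,(f\circ\zeta)\,d\mu=\int\one_{C\cap K}\,f\,d\hh$. So the conditional probability of $C$ given $\zeta$ is $\one_{C\cap K}\circ\zeta$. As this takes only the values $0$ and $1$, it equals $\one_C$ almost surely.

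Now let $n>1$, $z=(y_2,\ldots,y_n)$ and $\varepsilon>0$. By Fact~\ref{fact:vc} there are $b_1,\ldots,b_m$ such that every $\psi(y_1,b)$ is within $\varepsilon$ of some $\psi(y_1,b_l)$ in $\mu$-measure. By Borel-definability, $l$ can be chosen as a Borel function of the type of $b$ over a small model. Approximate its level sets in $\mu^{(n-1)}$-measure by a definable partition $(\chi_l(z))_l$. Then $\psi$ is within $2\varepsilon$ of $\bigvee_l\big(\psi(y_1,b_l)\wedge\chi_l(z)\big)$. The latter is a condition on the phases by induction, and $\varepsilon$ was arbitrary.
\end{proof}

A \emph{coupling} is an idempotent measure $\rho$ on $G\times G$, finitely satisfiable in $M$, both of whose marginals are $\mu$. The image of $\mu$ on the diagonal is one example. We need a second. Let $\mu'$ be the image of $\mu$ under $y\mapsto(1,y)$.

\begin{lemma}\label{lem:coupling}
There is a coupling $\rho$ with $\rho*\mu'=\rho$.
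\end{lemma}

\begin{proof}
The measures on $G\times G$ which are finitely satisfiable in $M$ and have both marginals $\mu$ form a nonempty compact semigroup $\mathcal C$. By Fact~\ref{fact:morley}, $\mathcal C*\mu'$ is a compact left ideal of $\mathcal C$. By the Ellis--Numakura lemma it contains an idempotent $\rho$. Since $\mu'*\mu'=\mu'$, we have $\rho*\mu'=\rho$.
\end{proof}

\begin{definition}\label{def:path}
Let $\rho$ be a coupling, $k\in K$, and $t_1<\dots<t_n$ a finite linear order of \emph{times}. Let $((y^0_l,y^1_l))_{l\leqslant n}$ be distributed according to $\rho^{(n)}$. The \emph{$\rho$-path with offset $k$} consists of the points and labels
$$x^v_{t_l}:=y^v_1\cdots y^v_l\quad(v=0,1),\qquad\kappa^0_t:=\zeta(x^0_t),\qquad\kappa^1_t:=k\,\zeta(x^1_t).$$
The family $(x^0_t,\kappa^0_t)_t$ is a \emph{$\mu$-path}. Its law does not depend on $\rho$ or $k$, and is denoted by $P_n$.
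\end{definition}

Here and below, the law of a tuple of group elements and labels is the joint law of the labels and of the type of the elements over $N_0$.

By idempotence, the restriction of a path to a subset of the times is again a path of the same kind. By Lemma~\ref{lem:mu}, for each $v$ the labels $\kappa^v_t$ are independent and Haar distributed, and almost surely
\begin{equation}\label{eq:labels}
\kappa^v_t=\kappa^v_s\,\zeta\big((x^v_s)^{-1}x^v_t\big)\qquad(s<t).
\end{equation}
Also, under $P_n$, every formula in the points is almost surely a measurable condition on the labels.

\subsection{Interleaving}
For a nonempty set $I$ of times, record the labels and the relative positions:
$$a^v_I:=\Big(\big((x^v_s)^{-1}x^v_t\big)_{s<t\text{ in }I},\ (\kappa^v_t)_{t\in I}\Big),\qquad b_I:=(a^0_I,a^1_I).$$

\begin{proposition}\label{prop:interleaving}
For every $\rho$-path with any offset, and all disjoint nonempty sets of times $I$ and $J$, the tuples $(a^0_I,b_J)$ and $(a^1_I,b_J)$ have the same law.
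\end{proposition}

\begin{proof}
These laws depend only on the order type of $(I,J)$, so we may add times freely. The set $J$ cuts the other times into intervals, which we call the gaps of $J$. We argue by induction on the number $m$ of gaps meeting $I$.

Let $I_1<\dots<I_m$ be the parts of $I$ in these gaps. Fix $R$. Choose pairwise disjoint sets $I^1,\ldots,I^R$, each with the same order type over $J$ as $I$, whose parts satisfy
$$I^1_j<I^2_j<\dots<I^R_j\quad(j\neq2),\qquad I^R_2<\dots<I^2_2<I^1_2.$$

\begin{clm*}
The law of $(a^{v_1}_{I^1},\ldots,a^{v_R}_{I^R})$ does not depend on $\bar v\in\{0,1\}^R$.
\end{clm*}

Suppose $m=1$, so that $I^1<\dots<I^R$. Consider the steps of the path on $I^1\cup\dots\cup I^R$. Of each step inside $I^l$ we use only coordinate $v_l$, whose law is $\mu$. These coordinates are therefore jointly distributed as a Morley power of $\mu$, whatever $\bar v$ is.

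The step arriving at $\min I^l$ enters the tuple only through its two phases. The label $\kappa^{v_l}_{\min I^l}$ is a function of the earlier phases, multiplied on the right by one of these two. That factor is Haar distributed, and independent both of the earlier phases and of the joint type of all the inner steps. So the labels $\kappa^{v_l}_{\min I^l}$ are independent, Haar distributed and independent of the inner steps. The other labels are determined by \eqref{eq:labels}. This proves the claim for $m=1$. It also shows that $a^0_L$ and $a^1_L$ have the same law for every set of times $L$.

Suppose $m\geqslant2$. For $1\leqslant l<R$ put
$$J_l:=I^1\cup\dots\cup I^l,\qquad L_l:=I^{l+1}\cup\dots\cup I^R.$$
The first two parts of $I^{l+1},\ldots,I^R$ all lie between $I^l_1$ and $I^l_2$, hence in one gap of $J_l$. For each $j\geqslant3$, their $j$-th parts lie in one gap of $J_l$. Thus $L_l$ meets at most $m-1$ gaps of $J_l$.

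If $v_{l+1}=\dots=v_R=v$, then the last $R-l$ entries of our tuple are part of $a^v_{L_l}$, and the first $l$ entries are part of $b_{J_l}$. By the induction hypothesis, we can replace this common value by $v_l$ without changing the law. Doing so for $l=R-1,\ldots,1$ makes $\bar v$ constant. The two constant vectors give the same law by the previous paragraph. The claim is proved.

Write $a=(e,\bar\kappa)$ and $b=(e',\bar\kappa')$, separating group elements from labels. It suffices to compare the expectations of functions
$$\Phi(a,b)=\one[\varphi(e,e')]\,f(\bar\kappa)\,f'(\bar\kappa'),$$
where $\varphi$ is over $N_0$ and $f,f'$ are continuous with values in $[-1,1]$. Put $\alpha_v:=\EE\,\Phi(a^v_I,b_J)$; this is unchanged if $I$ is replaced by $I^l$. Given $\bar v$, put $\xi_l:=2v_l-1$ and write $a^{v_l}_{I^l}=(e^l,\bar\kappa^l)$. Then
$$\sum_{l\leqslant R}\xi_l\alpha_{v_l}\leqslant\EE\,\max_c\Big|\sum_{l\leqslant R}\xi_l\,\one[\varphi(e^l,c)]\,f(\bar\kappa^l)\Big|.$$
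The maximum is a continuous function of the labels and of $\tp(e^1\ldots e^R/N_0)$. By the claim, we may compute its expectation with $a^0_{I^l}$ in place of $a^{v_l}_{I^l}$, keeping the signs $\xi_l$. Averaging over the signs and using Fact~\ref{fact:vc}, we get
$$\tfrac R2(\alpha_1-\alpha_0)\leqslant\sqrt{2R\log\big(2(R+1)^d\big)},$$
where $d$ depends only on $\varphi$. Letting $R\to\infty$ gives $\alpha_1\leqslant\alpha_0$. The same argument for $-\Phi$ gives equality.
\end{proof}

\subsection{Alignment and gluing}
Now let the times be $\{1,\ldots,q\}\times\{1,\ldots,n\}$, ordered lexicographically. The \emph{$i$-th window} of coordinate $v$ is the sample
$$\sigma^v_i:=(x^v_{(i,l)},\kappa^v_{(i,l)})_{l\leqslant n}.$$
We keep $q$ fixed. ``With high probability'' means with probability tending to $1$ as $n\to\infty$.

\begin{proposition}\label{prop:align}
Fix a coupling, an offset, a seminorm and $\varepsilon>0$. With high probability there is $g\in G$ such that $\|(g,1)\sigma^1_i-\sigma^0_i\|\leqslant\varepsilon$ for all $i\leqslant q$.
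\end{proposition}

\begin{proof}
Take a path with $2n$ times in each window, grouped in pairs. Split each pair between two sets $I$ and $J$. This gives windows $\sigma^v_{I,i}$ and $\sigma^v_{J,i}$ of length $n$. By Lemma~\ref{lem:discrepancy}(1) and Fubini's theorem, we can fix a splitting for each $n$ so that, with high probability,
\begin{equation}\label{eq:split}
\|\sigma^v_{I,i}-\sigma^v_{J,i}\|\leqslant\varepsilon/2\qquad(v=0,1;\ i\leqslant q).
\end{equation}

Let $E_v$ be the event that some $g\in G$ satisfies $\|(g,1)\sigma^v_{I,i}-\sigma^0_{J,i}\|\leqslant\varepsilon/2$ for all $i$. It is unaffected by a left translation of all the $I$-points, or of all the $J$-points. So it depends only on $(a^v_I,b_J)$, in the same way for both values of $v$.

This condition is closed in the space of types and labels. Indeed, the seminorm depends only on the labels and on the family of subsets which finitely many formulas cut out of the finitely many points involved. It is continuous in the labels, and the existence of $g$ producing a given family is first-order.

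By \eqref{eq:split}, $E_0$ holds with high probability, with $g=1$. By Proposition~\ref{prop:interleaving}, so does $E_1$. Combining $E_1$ with \eqref{eq:split} for $v=1$ proves the assertion for the path restricted to $J$.
\end{proof}

The next proposition concerns a single $\mu$-path, so we drop the superscript.

\begin{proposition}\label{prop:requirements}
Fix a seminorm and $\varepsilon>0$. Each instance of the following statements holds with high probability for the windows $\sigma_1,\ldots,\sigma_q$ of a $\mu$-path.
\begin{enumerate}[(R1)]
\item Given $i_1<\dots<i_r$ and $\Phi\in C(S_{G^r}(N_0)\times K^r)$, the average of $\Phi$ over $\sigma_{i_1}\times\dots\times\sigma_{i_r}$ is within $\varepsilon$ of $\int\Phi\,dP_r$.
\item Given $k\in K$ and a set $W$ of indices, some $g\in G$ satisfies $\|(g,k)\sigma_i-\sigma_i\|\leqslant\varepsilon$ for all $i\in W$.
\item Let nonempty sets of indices $W_j$ and indices $s_j,t_j$ be given, with
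$$W_1<s_1<t_1<W_2<\dots<s_{r-1}<t_{r-1}<W_r.$$
For a proportion at least $1-\varepsilon$ of the choices of points $y_j$ from $\sigma_{s_j}$ and $z_j$ from $\sigma_{t_j}$, there are $(g_j,\ell_j)\in G\times K$ such that
$$g_{j+1}g_j^{-1}=z_jy_j^{-1}\quad(j<r),\qquad\|(g_j,\ell_j)\sigma_i-\sigma_i\|\leqslant\varepsilon\quad(j\leqslant r,\ i\in W_j).$$
\end{enumerate}
\end{proposition}

\begin{proof}
(R1) At each increasing $r$-tuple of times, $\Phi$ is almost surely a fixed bounded measurable function of the $r$ labels. The labels are independent. So the average has mean $\int\Phi\,dP_r$ and variance $O(1/n)$.

(R2) Apply Proposition~\ref{prop:align} to the diagonal coupling with offset $k$. In this case $\sigma^1_i=(1,k)\sigma^0_i$.

(R3) Fix the times at which $y_j$ and $z_j$ are taken. The probability that the required elements exist does not depend on this choice. By Markov's inequality, it suffices to show that it tends to $1$.

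Regard our path as coordinate $0$ of a $\rho$-path with offset $1$, where $\rho$ comes from Lemma~\ref{lem:coupling}. We cut out of coordinate $0$ the pieces between $y_j$ and $z_j$. Precisely, put
$$c_1:=1,\qquad c_{j+1}:=z_jy_j^{-1}c_j,$$
and let $\widehat x_t:=c_j^{-1}x_t$ for times $t$ in the windows indexed by $W_j$.

Consider the pair $(\widehat x_t,x^1_t)$ on these times. Its steps within each $W_j$ are unchanged. If $t$ is the last time of $W_j$ and $t'$ is the first time of $W_{j+1}$, then
$$\widehat x_t^{\,-1}\widehat x_{t'}=(x_t^{-1}y_j)(z_j^{-1}x_{t'}).$$
So the step from $t$ to $t'$ is the product of three consecutive steps of the $\rho$-path, with coordinate $0$ of the middle one replaced by $1$. Since $\rho*\mu'*\rho=\rho$, the pair is again a $\rho$-path. By \eqref{eq:labels}, the windows of $\widehat x$ have the form
$$\widehat\sigma_i=(c_j,\ell_j)^{-1}\sigma_i\qquad(i\in W_j)$$
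for some $\ell_j\in K$.

Apply Proposition~\ref{prop:align} to both $\rho$-paths. With high probability there are $g,g'\in G$ such that, for all $i\in\bigcup_jW_j$,
$$\|(g,1)\sigma^1_i-\sigma_i\|\leqslant\varepsilon/2,\qquad\|(g',1)\sigma^1_i-\widehat\sigma_i\|\leqslant\varepsilon/2.$$
Then $\|(g'g^{-1},1)\sigma_i-\widehat\sigma_i\|\leqslant\varepsilon$. The elements $g_j:=c_jg'g^{-1}$ and $\ell_j$ are as required.
\end{proof}

\section{The stabilizer of a path}\label{sec:H}

\subsection{An indiscernible sequence of windows}
Let $N_1\succ N_0$ be $|N_0|^+$-saturated. Let $\mathcal N$ be the structure with sorts for $N_1$, $\mathbb R$, $K$ and the samples in $G(N_1)\times K$, equipped with all relations on these sorts. Let $\FC^+\succ\mathcal N$ be a monster model. From now on, $\FC$ is its reduct to the language of $T$. The word ``definable'' refers to $\FC$, and ``internal'' means definable in $\FC^+$.

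Each instance of (R1)--(R3) is a first-order statement of $\mathcal N$ about finitely many samples. Consider the partial type in variables $(\sigma_i)_{i\in\QQ}$ consisting of all instances, for all seminorms, all $\varepsilon>0$ and all choices of finitely many indices in the prescribed order.

This partial type is finitely satisfiable in $\mathcal N$. Indeed, by Proposition~\ref{prop:requirements}, finitely many instances hold simultaneously with positive probability for large $n$, and $N_1$ realizes every type over $N_0$ in finitely many variables. By Ramsey's theorem and compactness, the partial type is realized in $\FC^+$ by an $\mathcal N$-indiscernible sequence $(\sigma_i)_{i\in\QQ}$ of hyperfinite samples. We fix this sequence.

For $i_1<\dots<i_r$, the standard parts of the internal averages over $\sigma_{i_1}\times\dots\times\sigma_{i_r}$ define a regular probability measure $\lambda_{i_1\ldots i_r}$ on $S_{G^r}(\FC)\times K^r$. Its $r$ labelled coordinates are stochastically independent, with laws $\lambda_{i_1},\ldots,\lambda_{i_r}$. By (R1),
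\begin{equation}\label{eq:restriction}
\lambda_{i_1\ldots i_r}\text{ restricts to }P_r\text{ over }N_0.
\end{equation}
In particular, over $N_0$, each $\lambda_i$ is the image of $\mu$ on the graph of $\zeta$.

By Lemma~\ref{lem:discrepancy}(2) and transfer, $\lambda_i$ is approximated arbitrarily well in each seminorm by finite samples in $G\times K$. Here nonstandard labels are replaced by their standard parts. Fix a small model $N\supseteq N_0$ containing the points of such samples, for all $i$, all seminorms and all rational errors. The marginal of $\lambda_i$ on $S_G(\FC)$ is then uniformly approximated by finite averages over $N$, so it is generically stable.

\subsection{The subgroup and the homomorphism}
For nonempty $U\subseteq\QQ$, put
$$H^+(U):=\{(g,k)\in G\times K:(g,k)\lambda_i=\lambda_i\text{ for all }i\in U\},$$
and let $H(U)$ be the projection of this group to $G$. We set $H:=H(\QQ)$.

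\begin{proposition}\label{prop:H}
\begin{enumerate}[(1)]
\item $H(U)$ is type-definable over $N$. It is the intersection of the groups $H(W)$ for finite nonempty $W\subseteq U$.
\item $H^+(U)$ is the graph of an epimorphism $\theta_U:H(U)\to K$. Preimages of closed sets under $\theta_U$ are type-definable over $N$.
\item The map $\theta:=\theta_\QQ$ satisfies $\nn(\theta(h))=hG^{000}_M$ for all $h\in H$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a finite sample $\sigma$ over $N$, the quantity $\|(g,k)\sigma-\sigma\|$ is a continuous function of $(\tp(g/N),k)$. By uniform approximation, the same is true for $\lambda_i$. So $H^+(U)$ is given by a closed subset of $S_G(N)\times K$. Since $K$ is compact, this proves (1), and also the assertion about preimages in (2).

Suppose $(1,k)\in H^+(U)$. Over $N_0$, both $\lambda_i$ and $(1,k)\lambda_i$ are then concentrated on the graph of $\zeta$, which forces $k=1$. Hence $H^+(U)$ is the graph of a homomorphism. It is onto by (R2) and saturation.

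For (3), take $(p,\kappa)\in\supp\lambda_0$. Then $(hp,\theta(h)\kappa)\in\supp\lambda_0$ as well. If $a$ realizes $p$ over a small model containing $N_0$ and $h$, then \eqref{eq:restriction} gives $\zeta(a)=\kappa$ and $\zeta(ha)=\theta(h)\kappa$. Applying $\nn$, we obtain $aG^{000}_M=\nn(\kappa)$ and $haG^{000}_M=\nn(\theta(h))\nn(\kappa)$.
\end{proof}

The next lemma shows that the kernel fixes almost every point of almost every window, as far as a given formula can see.

\begin{lemma}\label{lem:kernel}
For every formula $\varphi(x,y)$ there is $d$ with the following property. For each $c$, all but at most $d$ indices $i$ satisfy
$$\lambda_i\big(\varphi(x,c)\,\triangle\,\varphi(hx,c)\big)=0\qquad\text{whenever }(h,1)\lambda_i=\lambda_i.$$
\end{lemma}

\begin{proof}
Take $d$ from Fact~\ref{fact:vc} and fix $c$. Let $v_i(\kappa)$ be the conditional $\lambda_i$-probability of $\varphi(x,c)$ given the label $\kappa$. Put $B_i:=\{\kappa:0<v_i(\kappa)<1\}$.

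If $\hh(B_i)=0$, then $\varphi(x,c)$ coincides $\lambda_i$-almost everywhere with the condition $v_i(\kappa)=1$. If also $(h,1)\lambda_i=\lambda_i$, then $\varphi(hx,c)$ coincides almost everywhere with the same condition. So it suffices to show that $\hh(B_i)>0$ for at most $d$ indices.

Suppose this holds for $i_1<\dots<i_{d+1}$. Put $B:=B_{i_1}\times\dots\times B_{i_{d+1}}$, and work with $\lambda_{i_1\ldots i_{d+1}}$. For $A\subseteq\{1,\ldots,d+1\}$, let $\varphi_A(\bar x,y)$ say that $\varphi(x_l,y)$ holds exactly for $l\in A$. By independence, the conditional probability of $\varphi_A(\bar x,c)$ given the labels is positive almost everywhere on $B$.

By \eqref{eq:restriction} and Lemma~\ref{lem:mu}(3), the formula $\exists y\,\varphi_A(\bar x,y)$ is almost surely a condition on the labels. Hence it holds almost surely when the labels lie in $B$. This is so for every $A$. Therefore $\{x_1,\ldots,x_{d+1}\}$ is shattered with positive probability, a contradiction.
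\end{proof}

\section{Amenability and the connected component}\label{sec:main}

\subsection{Gluing copies of $H$}
For $j\geqslant1$, put $U_j:=(j,j+1)\cap\QQ$ and $H_j:=H(U_j)$. By indiscernibility, there is an automorphism $\tau_j$ of $\FC^+$ over $\mathcal N$ taking $(\sigma_i)_{i\in\QQ}$ onto $(\sigma_i)_{i\in U_j}$, preserving the order. It maps $H$ onto $H_j$ and $\ker\theta$ onto $\ker\theta_{U_j}$.

Fix $r$. For $\bar w\in G^{r-1}$ and $\bar h\in G^r$, put
$$\Sol(\bar w):=\{\bar g\in G^r:g_{j+1}g_j^{-1}=w_j\text{ for }j<r\},\qquad\bar h\cdot\bar w:=(h_{j+1}w_jh_j^{-1})_{j<r}.$$
The set $\Sol(\bar w)$ is nonempty, and any $\bar g\in\Sol(\bar w)$ satisfies
\begin{equation}\label{eq:sol}
\Sol(\bar h\cdot\bar w)=\{(h_1g_1s,\ldots,h_rg_rs):s\in G\}.
\end{equation}
In particular, the solutions are described by a single parameter $s$, however large $r$ is. Below, probabilities of definable conditions are standard parts of internal averages.

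\begin{lemma}\label{lem:gluing}
Let $X_j\supseteq H_j$ be definable subsets of $G$, for $j\leqslant r$. Let $\Psi$ be a finite family of definable subsets of $G^{r-1}$, and let $\varepsilon>0$. There is a random tuple $\bar w\in G^{r-1}$, with internal hyperfinite distribution, such that:
\begin{enumerate}[(1)]
\item with probability $1$, $\Sol(\bar w)$ meets $X_1\times\dots\times X_r$;
\item for $\bar h\in\prod_jH_j$, the tuples $\bar w$ and $\bar h\cdot\bar w$ lie in any given definable set with the same probability;
\item for $\bar h\in\prod_j\ker\theta_{U_j}$ and $Z\in\Psi$, the probability that $Z$ contains exactly one of $\bar w$ and $\bar h\cdot\bar w$ is at most $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:H}(1) and compactness, choose finite nonempty $W_j\subseteq U_j$ with $H(W_j)\subseteq X_j$. Let $m$ be large. For each $j<r$, choose $m$ indices in $U_j$ above $W_j$, and $m$ indices in $U_{j+1}$ below $W_{j+1}$. Draw $s_j$ uniformly from the former and $t_j$ from the latter. Then draw a point $y_j$ from $\sigma_{s_j}$ and a point $z_j$ from $\sigma_{t_j}$. All draws are independent. Put $w_j:=z_jy_j^{-1}$.

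(1) For a seminorm and $\delta>0$, consider the internal set of those $g$ for which some internal label $\ell$ satisfies $\|(g,\ell)\sigma_i-\sigma_i\|\leqslant\delta$ for all $i\in W_j$. These sets form a directed family. Its intersection is $H(W_j)$, by saturation and by taking the standard part of $\ell$. Hence one of these sets is contained in $X_j$. Now (1) follows from (R3), which holds with arbitrarily small error.

(2) We pass from $\bar w$ to $\bar h\cdot\bar w$ by the $2(r-1)$ substitutions
$$y_j\mapsto h_jy_j,\qquad z_j\mapsto h_{j+1}z_j.$$
In each of them, the point comes from a window whose measure on $G$ is fixed by the multiplier. So, for every value of the other variables, the substitution changes the average of a definable condition only infinitesimally. Averaging over the other variables gives (2).

(3) Perform the same substitutions one at a time. Each time, membership in $Z$ is a formula in the point being changed, with everything else as parameters. Let $d$ bound the constants of Lemma~\ref{lem:kernel} for these finitely many formulas. It does not depend on $m$ or $\bar h$. For every value of the parameters, a substitution changes the truth value with probability at most $d/m$. So (3) holds once $2rd/m\leqslant\varepsilon$.
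\end{proof}

\subsection{Amenability}

\begin{theorem}\label{thm:amenable}
$H$ is definably amenable.
\end{theorem}

\begin{proof}
Suppose not. By compactness, finitely many of the equations $\nu(h^{-1}A)=\nu(A)$, with $h\in H$ and $A$ definable, have no solution among the measures concentrated on $H$. Separate the resulting compact convex subset of a Euclidean space from $0$ by a functional with integer coefficients. Repeating terms and passing to complements, we obtain $h_1,\ldots,h_m\in H$ and definable sets $A_1,\ldots,A_m$ such that
\begin{equation}\label{eq:dixmier}
\sum_{l\leqslant m}\big(\one_{A_l}(h_lg)-\one_{A_l}(g)\big)\geqslant1
\end{equation}
for all $g\in H$. By compactness, this holds for all $g$ in some definable $X\supseteq H$.

Let $h^j_l$, $A^j_l$ and $X_j$ be the images of these data under $\tau_j$. Fix $r$, and take $\bar w$ from Lemma~\ref{lem:gluing}. For $\bar l\in\{1,\ldots,m\}^r$ and $\xi\in\{\pm1\}^r$, put
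$$V_{\bar l,\xi}(\bar w):=\max_{\bar g\in\Sol(\bar w)}\ \sum_{j\leqslant r}\xi_j\,\one_{A^j_{l_j}}(g_j).$$
This function takes finitely many values, on definable sets. Let $\bar h_{\bar l,\xi}\in\prod_jH_j$ have $j$-th entry $h^j_{l_j}$ if $\xi_j=1$, and $1$ otherwise.

With probability $1$, there is $\bar g\in\Sol(\bar w)\cap\prod_jX_j$. The coordinatewise product $\bar h_{\bar l,\xi}\,\bar g$ then lies in $\Sol(\bar h_{\bar l,\xi}\cdot\bar w)$. Using it to bound the maximum from below, and applying \eqref{eq:dixmier}, we get
$$\Av_{\bar l,\xi}V_{\bar l,\xi}(\bar h_{\bar l,\xi}\cdot\bar w)\geqslant\sum_{j\leqslant r}\frac1{2m}\sum_{l\leqslant m}\big(\one_{A^j_l}(h^j_lg_j)-\one_{A^j_l}(g_j)\big)\geqslant\frac r{2m}.$$
By Lemma~\ref{lem:gluing}(2), it follows that
$$\EE\,\Av_{\bar l,\xi}V_{\bar l,\xi}(\bar w)\geqslant\frac r{2m}.$$

On the other hand, fix any $\bar w$, $\bar l$ and $\bar g\in\Sol(\bar w)$. All the sets $A^j_l$ are instances of one formula, which does not depend on $r$. By Fact~\ref{fact:vc}, there are at most $(r+1)^d$ vectors
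$$\big(\one_{A^j_{l_j}}(g_js)\big)_{j\leqslant r}\qquad(s\in G),$$
with $d$ independent of $r$. By \eqref{eq:sol} and \eqref{eq:massart},
$$\Av_\xi V_{\bar l,\xi}(\bar w)\leqslant\sqrt{2rd\log(r+1)}.$$
For large $r$ the two estimates contradict each other.
\end{proof}

\subsection{The kernel}

\begin{theorem}\label{thm:kernel}
$\ker\theta=H^{00}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:H}, $\ker\theta$ is type-definable of bounded index in $H$, so it contains $H^{00}$.

Suppose $h\in\ker\theta\setminus H^{00}$. For $g\in H$, the elements $g$ and $hg$ lie in different cosets of $H^{00}$, so they have different types over $N$. By compactness, there are a definable $X\supseteq H$ and a colouring $\chi$ of $G$ by finitely many definable sets such that
\begin{equation}\label{eq:colour}
\chi(hg)\neq\chi(g)\qquad(g\in X).
\end{equation}
Let $h_j$, $\chi_j$ and $X_j$ be the images under $\tau_j$. Put $X'_j:=X_j\cap h_jX_j$; this set contains $H_j$.

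Fix $r$. For each $r$-tuple $\bar c$ of colours, let $Z_{\bar c}$ be the definable set of those $\bar w$ for which some $\bar g\in\Sol(\bar w)$ satisfies
$$g_j\in X'_j\quad\text{and}\quad\chi_j(g_j)=c_j\qquad(j\leqslant r).$$
For $\eta\in\{0,1\}^r$, put $\bar h^\eta:=(h_j^{\eta_j})_{j\leqslant r}$.

Apply Lemma~\ref{lem:gluing} to the sets $X'_j$ and the family $(Z_{\bar c})_{\bar c}$. Take $\varepsilon$ small enough for a union bound over all $\bar c$ and $\eta$. By (1), the random tuple lies in some $Z_{\bar c}$ with probability $1$. By (3), we can therefore find a value $\bar w$ and a tuple $\bar c$ such that
$$\bar h^\eta\cdot\bar w\in Z_{\bar c}\qquad\text{for every }\eta\in\{0,1\}^r.$$

Fix $\bar g\in\Sol(\bar w)$. By \eqref{eq:sol}, for each $\eta$ there is $s_\eta\in G$ with
$$h_j^{\eta_j}g_js_\eta\in X'_j\quad\text{and}\quad\chi_j(h_j^{\eta_j}g_js_\eta)=c_j\qquad(j\leqslant r).$$
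In particular, $g_js_\eta\in X_j$. Hence, by \eqref{eq:colour},
$$\chi_j(g_js_\eta)=c_j\quad\Longleftrightarrow\quad\eta_j=0.$$
The $r$ conditions $\chi_j(g_js)=c_j$ on $s$ are instances of one formula, which does not depend on $r$. We have shown that they can be given arbitrary truth values. Since $r$ is arbitrary, this contradicts NIP.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $G$ be a group definable over a model $M$ of an NIP theory, and let $K$ be an Ellis group of $(S_G(M),G(M))$. There are a subgroup $H\leqslant G$, type-definable over a small set, and a homomorphism $\theta:H\to K$ such that:
\begin{enumerate}[(1)]
\item $H$ is definably amenable;
\item $\theta$ induces an isomorphism of topological groups from $H/H^{00}$, with the logic topology, onto $K$, with the $\tau$-topology;
\item some generically stable $H$-invariant measure $\lambda$ on $G$ agrees with $\mu_K$ over $N_0$, and, for each $h\in H$, we have $\zeta(hx)=\theta(h)\zeta(x)$ for $\lambda$-almost every $x$;
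\item $\nn(\theta(h))=hG^{000}_M$ for every $h\in H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Theorem~\ref{thm:amenable}. By Proposition~\ref{prop:H}(2) and Theorem~\ref{thm:kernel}, $\theta$ induces a continuous bijective homomorphism $H/H^{00}\to K$. Both groups are compact Hausdorff, which gives (2).

For (3), let $\lambda$ be the marginal of $\lambda_0$ on $S_G(\FC)$. Use \eqref{eq:restriction} and the equality $(h,\theta(h))\lambda_0=\lambda_0$. Part (4) is Proposition~\ref{prop:H}(3).
\end{proof}

\begin{cor}\label{cor:cosets}
The definably amenable subgroup $H$ satisfies $G=H\cdot G^{000}_M$ and $H^{00}\leqslant G^{000}_M$. Thus both $G/G^{000}_M$ and $G/G^{00}$ are quotients of $H/H^{00}$, by the maps induced by inclusion.
\end{cor}

\begin{proof}
Both $\theta$ and $\nn|_K$ are onto, and $\ker\theta=H^{00}$. Apply Theorem~\ref{thm:main}(4).
\end{proof}

The theorem also transfers algebraic information to $K$. Any property of groups which is inherited by quotients, and holds for all definably amenable type-definable subgroups of $G$, holds for $K$. For example, $K$ satisfies every group law that $G$ satisfies.

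Our construction uses parameters outside $M$, and it leaves the following open.

\begin{question}
For which NIP groups can $H$ be chosen type-definable over $M$ in the Shelah expansion of $M$? For which can it be chosen definable?
\end{question}

\appendix
\section{Necessity of NIP}\label{sec:A}

\begin{proposition}
Let $M$ be the free group $F_2$, equipped with all relations. Its Ellis group is not a quotient of any definably amenable type-definable subgroup.
\end{proposition}

\begin{proof}
An epimorphism from $F_2$ onto the symmetric group $\mathfrak S_3$ extends to a semigroup epimorphism $S\to\mathfrak S_3$. This maps the Ellis group onto $\mathfrak S_3$, so the Ellis group is not abelian.

Any noncommuting $a,b\in F_2$ freely generate a subgroup. Choosing coset representatives, we obtain pairwise disjoint sets $A_1,A_2,B_1,B_2\subseteq F_2$ with
$$A_1\cup aA_2=F_2=B_1\cup bB_2.$$
Since all relations are named, these sets are definable uniformly in $(a,b)$. So such a decomposition exists for every noncommuting pair in the monster model, and no Keisler measure is invariant under both members of the pair. Hence every definably amenable type-definable subgroup is abelian.
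\end{proof}

\end{document}
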